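\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{Cantori with zero Lyapunov exponents and Greene's residue criterion: a counterexample}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every irrational $\alpha$ we construct an area-preserving twist map, given by a trigonometric polynomial of degree two, which has no essential invariant curve and whose Aubry--Mather set of rotation number $\alpha$ has zero Lyapunov exponents. Along the convergents of $\alpha$, the mean residues of the minimizing periodic orbits tend to $1$. Hence Greene's residue criterion, in the form conjectured by MacKay, fails for real-analytic maps, in particular at the golden mean. In the reversible two-harmonic family we also find a map without essential invariant curves whose residues converge to $-1$ along the convergents of $1-1/\sqrt2$. The examples come from a cubic tangency along a recurrent, non-periodic orbit.
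\end{abstract}

\section{Introduction}

\subsection{Background}

This paper is about the twist maps
$$F_V(x,r)=(x+r+V'(x),\ r+V'(x))$$
of the annulus $\T\times\R$, where $\T=\R/\Z$. For each irrational $\alpha$ there is a minimal set $K_\alpha$ of action-minimizing orbits with rotation number $\alpha$. It is either an essential (that is, homotopically non-trivial) invariant curve or a Cantor set, called a cantorus.

Greene \cite{Gr} proposed to detect invariant curves through the nearby periodic orbits, and his method has become a standard numerical test. The \emph{residue} of an orbit of period $q$ is $R=\frac14(2-\tr DF_V^q)$, and its \emph{mean residue} is $|R|^{1/q}$. MacKay \cite{M92} turned the method into a conjecture, which we state following \cite{AB}.

\medskip
\noindent{\bf Residue criterion.} {\it Let $p_k/q_k$ be a good sequence of rational approximations of $\alpha$, such as its convergents. Let $R_k$ be the residue of a minimizing periodic orbit with rotation number $p_k/q_k$. Then $\mu=\lim|R_k|^{1/q_k}$ exists. There is an invariant curve with rotation number $\alpha$ if $\mu\le1$, and there is none if $\mu>1$.}
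\medskip

Several parts of this picture are established. The residues tend to zero near an analytic Diophantine KAM curve \cite{FL,M92}, and they grow exponentially near a uniformly hyperbolic cantorus \cite{M92}. Arnaud and Berger \cite{AB} proved that $\mu>1$ excludes an invariant curve. The remaining implication, from $\mu\le1$ to the existence of a curve, is the one we disprove.

With bump functions, a cantorus with zero exponents can be obtained from an invariant curve carrying a Denjoy counterexample: one raises $V$ inside a wandering interval. Herman \cite{He} constructed such curves for maps of class $C^{3-\epsilon}$. See \cite{Wa,JF} for recent work on irregular invariant curves and Denjoy dynamics. This route is closed for analytic maps, which are the ones to which the criterion is applied in practice. In that class the closest precedent we know is numerical. Baesens and MacKay \cite{BM} located, in the two-harmonic family, a transition at which the golden cantorus acquires a second orbit of gaps, and they studied the scaling near it.

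Our mechanism comes from Leplaideur and Rios \cite{LR}. They build horseshoes at the boundary of uniform hyperbolicity with an explicit cubic tangency whose itinerary may be non-periodic; see also \cite{BDV,En,HMS}. Their tangency lies on a leaf which is accumulated from one side only. An orbit passing near it keeps an angle between the stable and unstable directions which is governed by the derivative of the cubic. This angle dominates the effect of the previous passage.

In \cite{LR} the critical orbit never returns, and the exponents stay away from zero. Here it has the itinerary of a rotation, so it returns at every scale. At a return with displacement $X$ the angle is about $3X^2$, while the coupling with the previous passage is much smaller than $X^3$. The domination therefore persists at every scale. However, each return cancels about two thirds of the logarithmic expansion gained since the previous one, and the exponent vanishes in the limit.

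We leave two questions open. Does the strict inequality $\mu<1$ force an invariant curve for an analytic map? Does the criterion hold when $V$ has a single harmonic?

\subsection{Statement of results}

\noindent{\bf Theorem A.} {\it For every irrational $\alpha$ there is a trigonometric polynomial $V$ of degree two with the following properties.
\begin{enumerate}
\item The map $F_V$ has no essential invariant curve.
\item The Lyapunov exponents of the invariant measure on $K_\alpha$ are zero.
\item Along the convergents of $\alpha$, the mean residues of the minimizing periodic orbits tend to $1$. Along any sequence of rationals tending to $\alpha$, their upper limit is at most $1$.
\item Some minimizing orbit with rotation number $\alpha$ is an orbit of cubic tangency between an analytic stable arc and an analytic unstable arc.
\end{enumerate}}

\noindent{\bf Corollary.} {\it The residue criterion is false for real-analytic twist maps, for every irrational $\alpha$ and every choice of the approximating sequence.}
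\medskip

In these examples the residues tend to $-\infty$ subexponentially. One might try to repair the criterion by requiring the residues of the minimizing orbits to be bounded. This fails too.

\medskip
\noindent{\bf Theorem B.} {\it There is $V(x)=a\cos2\pi x+b\cos4\pi x$ such that $F_V$ has no essential invariant curve, while the residues of the minimizing periodic orbits converge to $-1$ along the convergents of $1-1/\sqrt2$.}
\medskip

Besides the idea of \cite{LR}, we use three classical tools: the anti-integrable limit \cite{AA}, MacKay's renormalization of pairs along the continued fraction \cite{M83}, and counterterms as in KAM theory.

Section \ref{s2} introduces the family. Section \ref{s3} controls the returns to the critical region and selects the parameters. Exponents and residues are computed in Section \ref{s4}. Theorem B is proved in Section \ref{s5}, and the tangency is identified in Section \ref{s6}.

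\section{The map and the parameters}\label{s2}

Throughout, $\eps>0$ is small and $\delta=\eps^{1/6}$. The constants in $O(\cdot)$ are absolute, whereas $C_\eps$ may depend on $\eps$. We set $\Delta=\{z\in\mathbb C:|z|\le2\}$. Functions on $\Delta^m$ are holomorphic in a neighborhood of it, and $\|\cdot\|$ is the supremum norm on $\Delta^m$.

\subsection{Minimizing orbits}

Orbits of $F_V$ correspond to the real sequences such that
$$x_{n+1}+x_{n-1}=2x_n+V'(x_n).$$
An orbit is \emph{minimizing} if each finite piece minimizes the action $\sum\big(\frac12(x_{n+1}-x_n)^2+V(x_n)\big)$ with fixed ends. We use the following facts \cite{Ba}, in which $h$ denotes an increasing function with $h(\theta+1)=h(\theta)+1$.
\begin{itemize}
\item For each $p/q$ in lowest terms there are minimizing periodic orbits with this rotation number. Each has the form $x_n=h(np/q)$, and satisfies $\tr DF_V^q\ge2$ by \cite{MM}.
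\item For irrational $\alpha$, the minimizing orbits with rotation number $\alpha$ carry a unique invariant probability. Its support is $K_\alpha$, and it is the image of Lebesgue measure under a map $\theta\mapsto(h(\theta+n\alpha))_n$.
\item Minimizing orbits form a closed set, on which the rotation number is continuous.
\end{itemize}
The substitutions $x_n\mapsto x_n+n$ and $x_n\mapsto x_{-n}$ preserve minimality, residues and exponents. We may thus assume $0<\alpha<1/2$.

\subsection{The family of potentials}

The trigonometric polynomials
\begin{align*}
b_0&=\frac{4\cos2\pi x-\cos4\pi x}{3},& b_1&=\frac{8\sin2\pi x-\sin4\pi x}{12\pi},\\
b_2&=\frac{\cos2\pi x-\cos4\pi x}{6\pi^2},& b_3&=\frac{2\sin2\pi x-\sin4\pi x}{8\pi^3}
\end{align*}
have zero mean. They satisfy $b_i=x^i+O(x^4)$ for even $i$, and $b_i=x^i+O(x^5)$ for odd $i$. Our parameter is a real polynomial $J=J_0+J_1z+J_2z^2$ with $\|J\|\le2$. We define $V$ by $V(0)=0$ and
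$$V'=\eps^{-3}b_3+\eps^{-2}J_2b_2+\eps^{-1}(J_1-2\eps)b_1+J_0b_0 .$$
Then, for $|z|\le1/\eps$,
\begin{equation}\label{f}
f(z):=2\eps z+V'(\eps z)=z^3+J(z)+O\big(\eps^2|z|^4(1+|z|)\big).
\end{equation}
Write $x_n=m_n+\eps z_n$ with $m_n\in\Z$, and call $s_n=m_{n+1}-m_n$ the \emph{itinerary}. The equation of the orbits becomes
\begin{equation}\label{orbit}
f(z_n)=(\eps z_{n+1}+s_n)+(\eps z_{n-1}-s_{n-1}).
\end{equation}

\begin{lemma}\label{wells}
The map $F_V$ has no essential invariant curve. Let $x_n=h(\theta+n\rho)$ be minimizing, with $0\le\rho\le1$. If $\rho$ is irrational, exclude a countable set of $\theta$. Then for some $\theta'$ we have $x_n=\lfloor\theta'+n\rho\rfloor+\eps z_n$ with $|z_n|\le3/2$.
\end{lemma}

\begin{proof}
By Birkhoff's theorem (see \cite{He}), an essential invariant curve is a graph over $\T$. The induced circle map would lift to an increasing $\gamma$ with $\gamma(x)+\gamma^{-1}(x)=2x+V'(x)$. This is impossible, since $2+V''(1/2)=-\pi^{-2}\eps^{-3}+O(\eps^{-2})<0$.

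Let $m_n$ be the integer nearest to $x_n$. The integer nearest to $h(\theta)$ is a non-decreasing function of $\theta$ which commutes with the unit translation. Hence $m_n=\lfloor\theta'+n\rho\rfloor$, and $s_n\in\{0,1\}$.

The point $x_n$ minimizes $(x-\bar x)^2+V(x)$, where $\bar x=\frac12(x_{n-1}+x_{n+1})$. Comparison with the integer nearest to $\bar x$ gives $V(x_n)\le1/4$. A primitive of $b_3$ is $\sin^4(\pi x)/(4\pi^4)$. So for $|\eps z|\le1/2$,
$$V(\eps z)\ge\eps\big(4\pi^{-4}z^4-O(1+|z|^3)\big),$$
and $z_n=O(\eps^{-1/4})$. Now \eqref{f} and \eqref{orbit} give $|z_n^3+J(z_n)|\le1+O(\eps^{3/4})$. For $|z|\ge2$ the maximum principle yields $|J(z)|\le|z|^2/2$, so $|z_n|<2$. Finally $|z_n|^3\le3+O(\eps^{3/4})<27/8$.
\end{proof}

This proves item 1 of Theorem A for the whole family.

\subsection{Itineraries}\label{words}

The Christoffel word $w(p/q)$, of \emph{slope} $p/q$, has the letters
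$$\lfloor(n+1)p/q\rfloor-\lfloor np/q\rfloor,\qquad0\le n<q.$$
If $p'q-pq'=1$, the triangle with vertices $(0,0)$, $(q,p)$ and $(q+q',p+p')$ contains no other lattice point. Therefore
$$w\Big(\frac{p+p'}{q+q'}\Big)=w(p/q)\,w(p'/q').$$
It follows that the word of any rational in $[p/q,p'/q']$ is a concatenation of these two words. For an irrational $\rho$ in this interval, every finite piece of an itinerary from Lemma \ref{wells} occurs in such a concatenation, as one sees by approximating $\rho$ by rationals.

At each level $k\ge0$ we have a \emph{short} word $W$ and a \emph{long} word $N_0$, whose slopes are Farey neighbors enclosing $\alpha$. At level $0$ they are the letters $W=\mathtt1$ and $N_0=\mathtt0$. We \emph{mark} the left end of the word of smaller slope, and the right end of the other one.

Let $N_i$ be obtained by joining $N_{i-1}$ and $W$ along their unmarked ends, keeping the mark of $N_{i-1}$. It is the Christoffel word of the mediant. Let $j=j_k\ge0$ be such that $\alpha$ lies between the slopes of $N_j$ and $N_{j+1}$. At level $k+1$ the short word is $N_j$, and the long word is $N_{j+1}$ with its mark moved to the other end.

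We have $j_0=0$. Denote by $p_k/q_k$ the slope of the short word of level $k$. For $k\ge1$ these slopes are the convergents of $\alpha$, starting with $0/1$. The long word then has length $q_k+q_{k-1}$, and
\begin{equation}\label{q}
q_{k+1}-q_k=q_{k-1}+j_kq_k .
\end{equation}

\subsection{Segments of orbits}

A \emph{segment} of a word $s_0\dots s_{q-1}$ is a sequence $z_0,\dots,z_q$ in $[-2,2]$ which solves \eqref{orbit} for $0<n<q$. Its \emph{forces} at the left and right ends are $\eps z_1+s_0$ and $\eps z_{q-1}-s_{q-1}$. Two segments with a common end value $z$ join into a segment exactly when their two forces there add up to $f(z)$.

\begin{definition}
A \emph{pair} consists of two functions $\phi,\psi$ on $\Delta^2$, real at real points, with $\partial_2\phi=\partial_1\psi$. This common derivative $t$ is the \emph{coupling}. The pair \emph{represents} a marked word if the following holds for all $x,y\in[-2,2]$. There is a unique segment with value $x$ at the marked end and $y$ at the other end, and its forces at these ends are $\phi(x,y)$ and $\psi(x,y)$.
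\end{definition}

The letters $\mathtt0$ and $\mathtt1$, marked as above, are represented by $(\eps y,\eps x)$ and $(\eps y-1,\eps x+1)$.

\begin{lemma}\label{jacobi}
Let $(\phi,\psi)$ represent a word of length $q$. Assume that $\|\phi\|,\|\psi\|\le2$, and that $0<t\le1$ at real points. Along a segment with end values $x,y\in[-3/2,3/2]$ we have $\|DF_V^q\|\le C_\eps/t(x,y)$. If the segment is one period of a periodic orbit, with end value $z$, then
$$\tr DF_V^q=\frac{f'(z)-\partial_1\phi(z,z)-\partial_2\psi(z,z)}{t(z,z)}.$$
\end{lemma}

\begin{proof}
Say that the mark is on the left; the other case is symmetric. The segment is determined by $z_0$ and $z_1$, so it is analytic in $(x,y)$. Its two partial derivatives span the solutions $(v_n)$ of the linearized equation. All these solutions therefore satisfy
$$\eps v_1=\partial_1\phi\;v_0+t\,v_q,\qquad \eps v_{q-1}=t\,v_0+\partial_2\psi\;v_q .$$
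The derivatives are $O(1)$ by Cauchy's estimate, which gives the first claim. In the periodic case the linearized equation at $n=0$ reads
$$f'(z)v_0=(\partial_1\phi+\partial_2\psi)v_0+t(v_q+v_{-q}).$$
By the Cayley--Hamilton theorem, $v_q+v_{-q}=v_0\tr DF_V^q$.
\end{proof}

Every passage through the critical region will be handled by the next lemma.

\begin{lemma}\label{cubic}
Let $X$ be real with $0<|X|\le1.3$, and let
$$H(z)=z^3(1+\omega_1(z))-X^3(1+\omega_2(z)),\qquad\|\omega_1\|,\|\omega_2\|=O(\delta).$$
Then $H$ has exactly one zero $\zeta$ in the disc $|z-X|\le|X|/4$, and $\zeta=X(1+O(\delta))$. On this disc, $H'=3z^2+O(\delta X^2)$ and $H''=O(|X|)$. If $H$ is real at real points, then $\zeta$ is real and is the only zero of $H$ in $[-2,2]$.
\end{lemma}

\begin{proof}
Compare $H$ with $z^3-X^3$ by Rouch\'e's theorem. The disc stays at distance at least $3/8$ from $\partial\Delta$, so Cauchy's estimates apply to $\omega_1$ and $\omega_2$. Every zero in $\Delta$ satisfies $(z/X)^3=1+O(\delta)$, which gives the remaining claims.
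\end{proof}

The zero is simple, so it depends holomorphically, or continuously, on any parameters on which $H$ does.

\section{Returns to the critical region}\label{s3}

\subsection{The recursion}

We want the equation at the junction of two marked ends to have a triple zero at $z=0$ in the limit $k\to\infty$. The right $J$ is not known in advance. We therefore correct $f$ by a quadratic polynomial at each level, and later make all the corrections vanish.

Fix a sequence $u=(u_k)_{k\ge0}$ of real polynomials of degree at most two, with $\|u_k\|\le1$, and put $J=-1+2\delta u_0$. Let $\Pi$ denote the Taylor polynomial of degree two at $0$.

At level $k$ we have a short pair $(\phi,\psi)$ with coupling $t$, and a long pair $(\phi_0,\psi_0)$ with coupling $t_0$. At level $0$ these are the pairs of the letters $\mathtt1$ and $\mathtt0$. Set
$$\Sigma_k(z)=\phi(z,0)+\phi_0(z,0),\qquad d_k(y,z)=\psi(y,z)-\phi_0(z,0).$$
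Put $X_0=2^{1/3}$, and $X_k=d_k(0,0)^{1/3}$ for $k\ge1$. Put also
$$\tau_k=t(0,0),\qquad c_k=\frac{X_k^3}{\tau_k},\qquad\lambda_k=\frac{\tau_k}{3X_k^2}=\frac{X_k}{3c_k}.$$
Let $\eta_k$ be the largest norm of a first partial derivative of $\log t$ or $\log t_0$. The corrected function is
\begin{equation}\label{fk}
f_k=f-J+\Pi\Sigma_k+\delta X_k^3u_k .
\end{equation}
For $1\le i\le j+1$, where $j=j_k$, let $\zeta_i(x,y)$ be the zero near $X_k$ of
$$H_i(x,y,z)=f_k(z)-\psi_{i-1}(x,z)-\psi(y,z),$$
and let $D_i(x,y)=\partial_zH_i(x,y,\zeta_i)$. Define
$$\phi_i(x,y)=\phi_{i-1}(x,\zeta_i),\qquad\psi_i(x,y)=\phi(y,\zeta_i).$$
Implicit differentiation shows that this is a pair, with coupling $t_i$, and that
\begin{equation}\label{der}
\partial_x\zeta_i=\frac{t_{i-1}(x,\zeta_i)}{D_i},\qquad
\partial_y\zeta_i=\frac{t(y,\zeta_i)}{D_i},\qquad
t_i=\frac{t_{i-1}(x,\zeta_i)\,t(y,\zeta_i)}{D_i}.
\end{equation}
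At level $k+1$ the short pair is $(\phi_j,\psi_j)$, and the long pair is
$$(x,y)\mapsto\big(\psi_{j+1}(y,x),\ \phi_{j+1}(y,x)\big).$$
In particular, at each level $k\ge1$,
\begin{equation}\label{xi}
\psi_0(x,z)=\phi(z,\xi(x,z)),
\end{equation}
where $\xi$ is the last zero of the previous level, with its arguments exchanged.

\subsection{Control of the returns}

\begin{proposition}\label{main}
For $\eps$ small enough, independently of $\alpha$ and $u$, the recursion is defined at every level. Each level depends continuously on finitely many $u_l$. The couplings do not vanish and are positive at real points. For every $k$:
\begin{enumerate}
\item[(a)] $\eta_k\le\delta$ and $\|\Sigma_k+1\|\le\delta$;
\item[(b)] $2^{k/2-2}\le\eps c_k\le2^{k+1}$;
\item[(c)] if $k\ge1$, then $0<X_k\le0.8X_{k-1}$ and $\|d_k/X_k^3-1\|\le\delta$.
\end{enumerate}
Moreover, for $1\le i\le j_k+1$,
\begin{gather}
\zeta_i=X_k(1+O(\delta)),\qquad\|\nabla\zeta_i\|=O(\eps X_k),\label{E1}\\
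t_i(0,0)=\lambda_k\,t_{i-1}(0,0)(1+O(\delta)),\label{E2}\\
\|\Sigma_{k+1}-\Sigma_k\|=O(\tau_kX_k).\label{E3}
\end{gather}
\end{proposition}

\begin{proof}
At level $0$ we have $\eta_0=0$, $\Sigma_0=-1$ and $c_0=2/\eps$. Assume (a)--(c) up to level $k$. From these bounds alone we derive \eqref{E1}--\eqref{E3} with absolute constants, and then (a)--(c) at level $k+1$. We drop the index $k$ from $X,\tau,c,\lambda$. Note that $1/c=O(\eps)$ and $t=\tau(1+O(\delta))$. We also have $\|t_0\|\le\tau$. This is an equality for $k=0$, and otherwise follows from \eqref{E2} at the previous level.

\paragraph{The zeros.} By \eqref{f}, (a) and the maximum principle,
\begin{equation}\label{g}
f_k(z)-\Sigma_k(z)=z^3(1+O(\delta))+\delta X^3u_k(z).
\end{equation}
For $k=0$ only $i=1$ occurs, and $H_1=f_0-\Sigma_0-2-\eps(x+y)$. For $k\ge1$ we write
$$H_i=(f_k-\Sigma_k)(z)-d_k(y,z)-\big[\psi_{i-1}(x,z)-\phi(z,0)\big].$$
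By \eqref{xi} or by definition, $\psi_{i-1}(x,z)=\phi(z,w)$ for some $w\in\Delta$. So the bracket is $O(\tau)=O(\eps X^3)$. In both cases Lemma \ref{cubic} applies, and
$$\zeta_i=X(1+O(\delta)),\qquad D_i=3X^2(1+O(\delta)).$$

\paragraph{The couplings.} By \eqref{der}, $t_i=\lambda\,t_{i-1}(x,\zeta_i)(1+O(\delta))$. Hence $t_i$ does not vanish, it is positive at real points, and
\begin{equation}\label{geo}
\|t_i\|\le(2\lambda)^i\tau .
\end{equation}
Together with \eqref{der}, this gives $\|\nabla\zeta_i\|=O(\lambda)$ and proves \eqref{E1}. Next,
$$\partial_xD_i=\partial_z^2H_i\;\partial_x\zeta_i-\partial_2t_{i-1}(x,\zeta_i)=O(\|t_{i-1}\|/X),$$
and likewise $\partial_yD_i=O(\tau/X)$. As long as the partial derivatives of $\log t_{i-1}$ are bounded by $1$, we get from \eqref{der}
\begin{align*}
\|\partial_1\log t_i\|&\le\|\partial_1\log t_{i-1}\|+O(\|t_{i-1}\|/X^3),\\
\|\partial_2\log t_i\|&\le\|\partial_1\log t\|+O(\tau/X^3).
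\end{align*}
By \eqref{geo} and induction on $i$, both norms are at most $\eta_k+O(1/c)<1$. This proves \eqref{E2}, and $\eta_{k+1}\le\eta_k+O(1/c_k)$. Summing over the levels with (b), we obtain $\eta_l=O(\eps)$ for all $l\le k+1$.

Since $\phi_i(z,0)-\phi_{i-1}(z,0)=O(\|t_{i-1}\|X)$, we have
\begin{equation}\label{sides}
\phi_j(z,0)-\phi_0(z,0)=O(\tau X),\qquad\psi_{j+1}(0,z)-\phi(z,0)=O(\tau X).
\end{equation}
The sum of these two differences is $\Sigma_{k+1}-\Sigma_k$, which proves \eqref{E3}. As $\tau_lX_l=O(1/c_l)$, it follows that $\|\Sigma_{k+1}+1\|=O(\eps)$. So (a) holds at level $k+1$.

\paragraph{The next displacement.} For $k=0$ we find $d_1=1+O(\eps)$ and $\tau_1=\eps$. This gives (b) and (c) at level $1$, because $2^{-1/3}<0.8$.

Let now $k\ge1$, and set
$$e_i(x,x',z)=\psi_{i-1}(x,z)-\psi_i(x',z),\qquad\kappa_i(x,x',z)=\frac{e_i(x,x',z)}{t_{i-1}(x,z)}.$$
Then $d_{k+1}(y,z)=e_{j+1}(y,0,z)$. We show that all the $\kappa_i$ are close to one constant.

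By \eqref{xi} and $\eta_k=O(\eps)$,
$$e_1=\tau\,\big(\xi(x,z)-\zeta_1(x',z)\big)(1+O(\eps)).$$
The difference $\xi-\zeta_1$ equals $(X_{k-1}-X_k)(1+O(\delta))$, where $X_{k-1}-X_k\ge X_{k-1}/5$. Its gradient is $O(\eps X_{k-1})$, so it is constant up to a factor $1+O(\eps)$. The same is true of $t_0$, and $t_0(0,0)=\lambda_{k-1}\tau(1+O(\delta))$. Thus $\kappa_1=\kappa(1+O(\eps))$ for a constant
\begin{equation}\label{kappa}
\kappa=3c_{k-1}\Big(1-\frac{X_k}{X_{k-1}}\Big)(1+O(\delta))>0 .
\end{equation}
Also $\|e_1\|=O(\tau)=O(\eps X^3)$.

For $1\le i\le j$ put $\zeta=\zeta_i(x,z)$ and $\zeta'=\zeta_{i+1}(x',z)$. We have
$$H_{i+1}(x',z,\cdot)=H_i(x,z,\cdot)+e_i(x,x',\cdot).$$
Hence $e_i(x,x',\zeta)=(\zeta-\zeta')\bar D$, where $\bar D=3X^2(1+O(\delta))$ is the mean of the derivative of $H_{i+1}(x',z,\cdot)$ on $[\zeta',\zeta]$. So $|\zeta-\zeta'|=O(\|e_i\|/X^2)$. Lemma \ref{cubic} and Cauchy's estimate give
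$$\bar D-D_i(x,z)=O\big(X|\zeta-\zeta'|+\|e_i\|\big)=O(\|e_i\|/X).$$
On the other hand,
$$e_{i+1}(x,x',z)=\phi(z,\zeta)-\phi(z,\zeta')=t(z,\zeta)(\zeta-\zeta')\big(1+O(|\zeta-\zeta'|)\big).$$
Therefore $\|e_{i+1}\|=O(\lambda)\|e_i\|\le\frac12\|e_i\|$. Dividing by the expression of $t_i(x,z)$ in \eqref{der}, we get
$$\kappa_{i+1}(x,x',z)=\kappa_i(x,x',\zeta)\big(1+O(\|e_i\|/X^3)\big).$$
These errors add up to $O(\eps)$, whatever the size of $j$. So $\kappa_{j+1}=\kappa(1+O(\eps))$. Since $\eta_{k+1}=O(\eps)$,
$$d_{k+1}=\kappa\,\tau_{k+1}(1+O(\eps)),\qquad c_{k+1}=\kappa(1+O(\eps)).$$
Moreover $0<X_{k+1}^3\le\|e_1\|=O(\eps X_k^3)$. This proves (c).

For $k=1$, \eqref{kappa} gives $\eps c_2=6(1-2^{-1/3})+O(\delta)\in[1,2]$. For $k\ge2$ the previous level gave $X_k/X_{k-1}=O(\eps^{1/3})$, so $2\le c_{k+1}/c_{k-1}\le4$. This proves (b).
\end{proof}

\subsection{Choice of the parameters}

\begin{proposition}\label{param}
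There is a sequence $u$ such that $f_k=f$ for every $k$. For this $u$, the two pairs of level $k$ represent the two words of level $k$.
\end{proposition}

\begin{proof}
The admissible sequences $u$ form a convex set, compact in the product topology. Define
$$u'_k=\frac{\Pi(\Sigma_{k+1}-\Sigma_k)+\delta X_{k+1}^3u_{k+1}}{\delta X_k^3}.$$
The map $u\mapsto u'$ is continuous. By Proposition \ref{main}, $\|u_k'\|\le O(\eps/\delta)+0.8^3<1$. The Schauder--Tychonoff theorem provides a fixed point. There, the polynomial $\Pi\Sigma_k+\delta X_k^3u_k$ does not depend on $k$, and for $k=0$ it equals $J$. By \eqref{fk}, $f_k=f$.

A segment of $N_i$ with end values $x,y$ consists of a segment of $N_{i-1}$ and a segment of $W$. They share a value $z\in[-2,2]$ at their unmarked ends, subject to $H_i(x,y,z)=0$. By Lemma \ref{cubic}, the only solution is $z=\zeta_i(x,y)$. By induction, $(\phi_i,\psi_i)$ represents $N_i$.
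\end{proof}

This choice defines the potential $V$ of Theorem A. Segments are unique, so by Lemma \ref{wells} the pairs describe the minimizing orbits. No comparison of actions is needed.

\section{Lyapunov exponents and residues}\label{s4}

Put $T_k=-\log\tau_k$ and
\begin{equation}\label{Lam}
\Lambda_k=-\log\lambda_k=\tfrac13T_k+\tfrac23\log c_k+\log3 .
\end{equation}
The factor $\frac13$ is the effect of the cubic tangency.

\begin{lemma}\label{growth}
We have $T_k/q_k\to0$ and $\Lambda_k/q_k\to0$.
\end{lemma}

\begin{proof}
By \eqref{E2}, for $k\ge1$,
\begin{equation}\label{T}
T_{k+1}-T_k=\Lambda_{k-1}+j_k\Lambda_k+O(\delta(1+j_k)).
\end{equation}
By (b), $\Lambda_k+1\le T_k/3+C_\eps(k+1)$, while $q_k$ grows at least exponentially.

Take $M$ large. If $T_l\le Mq_l$ for $l\le k$, then $\Lambda_l+1\le Mq_l$ for these $l$. Comparing \eqref{T} with \eqref{q} gives $T_{k+1}\le Mq_{k+1}$. So $\ell=\limsup T_k/q_k$ is finite, and it is non-negative. The same comparison now gives
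$$T_{k+1}-T_k\le(\ell/3+o(1))(q_{k+1}-q_k).$$
Summing over $k$, we get $\ell\le\ell/3$. Hence $\ell=0$.
\end{proof}

We prove items 2 and 3 of Theorem A. Every value of one of our pairs has the form $\eps w+s$ with $|w|\le2$ and $|s|\le1$, so Lemma \ref{jacobi} applies. Consider a piece of a minimizing orbit from Lemma \ref{wells} which follows one of the two words of level $k$, of length $q\ge q_k$. Along it,
$$\log\|DF_V^q\|\le T_k+\Lambda_{k-1}+C_\eps\le\chi_kq,\qquad\chi_k:=\frac{T_k+\Lambda_{k-1}+C_\eps}{q_k}.$$
By Lemma \ref{growth}, $\chi_k\to0$.

By Section \ref{words}, for almost every orbit in $K_\alpha$, each finite piece of the itinerary is a concatenation of the two words of level $k$, apart from two end pieces of bounded length. The upper Lyapunov exponent is thus at most $\chi_k$ for every $k$. Since $F_V$ preserves area, both exponents vanish.

If $p/q$ is close enough to $\alpha$, the itinerary of a minimizing periodic orbit of rotation number $p/q$ is also such a concatenation. Its residue satisfies $|R|\le e^{\chi_kq}$. Hence the upper limit of the mean residues is at most $1$.

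Finally, consider a minimizing periodic orbit with rotation number $p_k/q_k$, where $k\ge1$. Its itinerary repeats the short word of level $k$. The value $z$ at the junctions satisfies $H(z,z,z)=0$, where
\begin{align*}
H(x,y,z)&=f(z)-\phi(z,x)-\psi(y,z)\\
&=(f-\Sigma_k)(z)-d_k(y,z)+O(\tau_k).
\end{align*}
By \eqref{g} and Lemma \ref{cubic}, $z=X_k(1+O(\delta))$, and there $\partial_3H=3X_k^2(1+O(\delta))$. Lemma \ref{jacobi} gives
\begin{equation}\label{res}
R_k=-\tfrac14e^{\Lambda_k}(1+O(\delta)).
\end{equation}
By Lemma \ref{growth}, $|R_k|^{1/q_k}\to1$. \qed

\begin{remark}
The golden mean corresponds to $\alpha=(3-\sqrt5)/2$, for which every $j_k$ is zero. By \eqref{Lam} and \eqref{T},
$$0\le T_{k+1}-T_k-\tfrac13T_{k-1}\le C_\eps k .$$
So $T_k$ is comparable to $\big((3+\sqrt{21})/6\big)^k$. By \eqref{res}, $\log|R_k|$ is comparable to $q_k^{\beta}$, with $\beta=0.486\dots$
\end{remark}

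\section{Bounded residues in the reversible family}\label{s5}

We now prove Theorem B, with the symbols $X_k,\tau_k,c_k,\Sigma_k,p_k,q_k$ defined anew. We take $J=J_1z$, so that $f$ is odd and $V$ is even. The tangency will be placed on a symmetric orbit.

\subsection{Symmetric itineraries}

Let $(p_0,q_0)=(1,1)$, $(p_1,q_1)=(0,1)$ and
$$(p_{k+1},q_{k+1})=2(p_k,q_k)+(p_{k-1},q_{k-1}).$$
For $k\ge1$ the $p_k/q_k$ are the convergents of $1-1/\sqrt2=[0;3,2,2,\dots]$. All the $q_k$ are odd. Let $P_k$ be the word of the increments of $\lfloor np_k/q_k+1/2\rfloor$, for $0\le n\le q_k$. It is a cyclic permutation of $w(p_k/q_k)$. We have
$$P_0=\mathtt1,\qquad P_1=\mathtt0,\qquad P_{k+1}=P_kP_{k-1}P_k .$$
To see this, consider the broken line with sides $(q_k,p_k)$, $(q_{k-1},p_{k-1})$, $(q_k,p_k)$. It is within vertical distance $1/q_{k+1}$ of its chord. Its heights over the integers are at distance at least $1/(2q_k)>1/q_{k+1}$ from $\Z+\frac12$. So the line and the chord round to the same integers.

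Each $P_k$ is a palindrome, so $(z_n)\mapsto(-z_{q_k-n})$ preserves its segments. We mark the left ends. The pair of $P_k$ will then have the form $\big(\phi_k(x,y),-\phi_k(-y,-x)\big)$, with coupling $t_k(x,y)=t_k(-y,-x)$. We start from $\phi_0=\eps y+1$ and $\phi_1=\eps y$.

\subsection{The symmetric recursion}

Put $\tau_k=t_k(0,0)$, $\Sigma_k(z)=\phi_k(z,0)-\phi_k(-z,0)$ and $X_1=1$. Fix odd real polynomials $u_k$, $k\ge1$, of degree at most one and with $\|u_k\|\le1$. Let $J=\delta u_1$, and define the odd function $f_k$ by \eqref{fk}. Set
$$H(x,w,z)=f_k(z)+\phi_k(-z,x)-\phi_{k-1}(z,-w).$$
Give the values $x,z,-w,y$ to the ends and the junctions of $P_kP_{k-1}P_k$, from left to right. The equations at the junctions are
\begin{equation}\label{sys}
H(-x,w,z)=0,\qquad H(y,z,w)=0.
\end{equation}
With $\zeta_k(x,y)$ the $z$-component of the solution, we define
$$\phi_{k+1}(x,y)=\phi_k(x,\zeta_k(x,y)),\qquad X_{k+1}^3=-\tau_k\,\zeta_k(0,0).$$
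The real numbers $X_k$ now alternate in sign. Put $c_k=|X_k|^3/\tau_k$ and $\nu_k=\tau_{k-1}/X_k^2$.

\begin{lemma}\label{sym}
For small $\eps$ the recursion is defined for all $k\ge1$, with non-vanishing couplings which are positive at real points. The partial derivatives of $\log t_k$ are bounded by $\delta$, and
$$\|\Sigma_k\|\le\delta,\qquad\nu_k\le\delta,\qquad c_k\ge2^{k-1}/\eps,\qquad0<|X_k|\le1.$$
Moreover $|X_{k+1}/X_k|^3=O(\eps)$ and $\|\Sigma_{k+1}-\Sigma_k\|=O(\tau_k|X_k|)$. For real $x,y$, the system \eqref{sys} has a unique solution in $[-2,2]^2$.
\end{lemma}

\begin{proof}
The displayed bounds hold for $k=1$, and $t_0=t_1=\eps$. Assume the bounds up to $k$, and write $X=X_k$. We have
\begin{align*}
H={}&(f_k-\Sigma_k)(z)+\big[\phi_k(z,0)-\phi_{k-1}(z,0)\big]\\
&+\big[\phi_k(-z,x)-\phi_k(-z,0)\big]+\big[\phi_{k-1}(z,0)-\phi_{k-1}(z,-w)\big].
\end{align*}
The first bracket is $-1$ if $k=1$. Otherwise it is $\tau_{k-1}\zeta_{k-1}(z,0)(1+O(\delta))$, and the previous step gave $\zeta_{k-1}=X_{k-1}(1+O(\delta))$. In both cases it is $-X^3(1+O(\delta))$. The second bracket is $O(\tau_k)=O(\eps|X|^3)$. Since \eqref{g} still holds, on $\Delta^3$ we get
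\begin{equation}\label{Hs}
H=z^3(1+O(\delta))-X^3(1+O(\delta))+O(\nu_kX^2|w|).
\end{equation}

For $|w|\le2|X|$, Lemma \ref{cubic} gives a zero $Z(x,w)=X(1+O(\delta))$, with $\partial_wZ=O(\nu_k)$ and $\partial_xZ=O(|X|/c_k)$. Thus $(z,w)\mapsto(Z(-x,w),Z(y,z))$ is a contraction of the bidisc of radius $2|X|$. Its fixed point solves \eqref{sys} and is holomorphic in $(x,y)$. Both of its components are $X(1+O(\delta))$ and have gradient $O(|X|/c_k)$.

For any solution in $[-2,2]^2$, \eqref{Hs} shows that $M=\max(|z|,|w|)$ satisfies $M^3\le2|X|^3+O(\delta X^2M)$. Hence $M\le2|X|$, and the solution is the fixed point.

Let $D$ and $D'$ be the values of $\partial_3H$ in the two equations. Both are $3X^2(1+O(\delta))$, and implicit differentiation gives
$$t_{k+1}(x,y)=\frac{t_k(x,z)\,t_{k-1}(z,-w)\,t_k(-w,y)}{DD'-t_{k-1}(z,-w)^2}.$$
The gradients of $D$ and $D'$ are $O(X^2/c_k)$. So the partial derivatives of $\log t_{k+1}$ exceed the bound for those of $\log t_k$ by at most $O(1/c_k)$. Also
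$$\phi_{k+1}(z,0)-\phi_k(z,0)=O(\tau_k|X|)=O(1/c_k).$$
Summing over the levels, these derivatives and $\|\Sigma_{k+1}\|$ are $O(\eps)$.

Finally $|X_{k+1}|^3=\tau_k|X|(1+O(\delta))=O(\eps|X|^3)$. It follows that
$$\nu_{k+1}=\Big|\frac{X_{k+1}}{\zeta_k(0,0)}\Big|=O(\eps^{1/3})\le\delta,\qquad c_{k+1}=\frac{9c_k}{\nu_k}(1+O(\delta))\ge2c_k .$$
This closes the induction.
\end{proof}

With Lemma \ref{sym} in place of Proposition \ref{main}, the fixed point argument of Proposition \ref{param} applies to the odd polynomials $u_k$. It gives a value of $J_1$ such that $f_k=f$ for all $k$. For this value, the pair defined by $\phi_k$ represents $P_k$.

\subsection{The periodic orbits}

Let $g_k=f-\Sigma_k$. By Lemma \ref{sym}, these odd functions converge, with remainder $O(\tau_k|X_k|)$. Since $\Pi g_k=\delta X_k^3u_k\to0$, the limit is $z^3G(z)$ with $G=1+O(\delta)$. Thus, for $|z|\le3/2$,
\begin{align*}
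g_k(z)&=z^3G(z)+O(\tau_k|X_k||z|),\\
g_k'(z)&=3z^2G(z)+O(|z|^3)+O(\tau_k|X_k|).
\end{align*}
A minimizing periodic orbit with rotation number $p_k/q_k$ repeats the word $P_k$. Its value $z$ at the junctions satisfies $f(z)=\phi_k(z,z)-\phi_k(-z,-z)$, that is,
\begin{equation}\label{per}
g_k(z)=2\tau_kz\,(1+O(\delta|z|)).
\end{equation}
By Lemma \ref{jacobi}, its trace is
$$\frac{g_k'(z)+O(\tau_k|z|)}{\tau_k(1+O(\delta|z|))}.$$
If $z=0$, the trace is $O(|X_k|)$. For large $k$ this contradicts minimality, which requires a trace of at least $2$. So $z\ne0$, and \eqref{per} gives
$$z^2G(z)=2\tau_k\big(1+O(|z|+|X_k|)\big).$$
Hence $z=O(\sqrt{\tau_k})\to0$, and the trace tends to $6$. The residue tends to $(2-6)/4=-1$. Together with Lemma \ref{wells}, this proves Theorem B. \qed

\section{Final remarks}\label{s6}

We return to the map and the notation of Section \ref{s3}, to establish item 4 of Theorem A and the Corollary.

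\subsection{The cubic tangency}

Let $A_k$ and $B_k$ be the words of level $k$ marked on the left and on the right, respectively. By \eqref{sides}, the forces at their marked ends, for the end values $(z,0)$, converge uniformly on $\Delta$. Call the limits $\phi^+(z)$ and $\phi^-(z)$. By \eqref{g},
$$f(z)-\phi^-(z)-\phi^+(z)=z^3(1+O(\delta)).$$
In the coordinates $(x_0,x_1)$, the analytic arcs
$$W^s=\{(\eps z,\phi^+(z))\},\qquad W^u=\{(\eps z,f(z)-\phi^-(z))\},\qquad-1\le z\le1,$$
therefore have a tangency of order exactly three at $z=0$.

The forward orbit of a point of $W^s$ is the limit, as $l\to\infty$, of the segments of $A_l$ with end values $(z,0)$. For $l>k$, the word $A_l$ is a concatenation of words of level $k$ beginning with $A_k$. By \eqref{E1}, the values at its junctions are $O(X_k)$. Again by \eqref{E1}, each value of a segment is a $1$-Lipschitz function of the two end values, for the maximum norm. So two orbits starting on $W^s$ stay $O(X_k)$-close after the word $A_k$, for every $k$. Thus $W^s$ is a stable arc. In the same way, $W^u$ is an unstable arc.

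The minimizing periodic orbits of Section \ref{s4} have junction values $z=O(X_k)$. Their two forces there are $\phi(z,z)$ and $\psi(z,z)=\phi_0(z,0)+O(X_k^3)$. These junctions therefore converge to the point of tangency, whose orbit is minimizing with rotation number $\alpha$. This completes the proof of Theorem A.

\subsection{Failure of the criterion}

Take the map of Theorem A and any sequence of rationals tending to $\alpha$. By item 3, either the mean residues do not converge, or they converge to some $\mu\le1$. The first case contradicts the criterion directly. In the second case, which occurs for the convergents, the criterion predicts an invariant curve. By item 1 there is none.

\end{document}
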